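\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks,citecolor=red,linkcolor=red]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Ap}[1]{[#1]_{\mathrm{A}_p}}
\newcommand{\Atwo}[1]{[#1]_{\mathrm{A}_2}}
\newcommand{\BMO}{\widetilde{\mathrm{BMO}}{}^{p}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[Sharp commutator bounds from scalar estimates]{Sharp commutator and matrix weighted bounds from scalar weighted estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

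\begin{abstract}
Let $T$ be any linear operator whose norm on $L^2(w)$ is at most $\phi(\Atwo{w})$ for every scalar A${}_2$ weight $w$. In terms of $\phi$ alone, we bound the commutators of $T$ with matrix symbols between two matrix weighted $L^p$ spaces, and we bound $T$ itself on $L^p(W)$. For $p=2$ the commutator obeys the scalar bound $\phi$ with no loss, while $T$ loses the factor $\Atwo{W}^{1/2}$. Our exponents are optimal for every $1<p<\infty$ and every nontrivial power $\phi$. In particular, the sharp matrix A${}_p$ bounds for Calder\'on--Zygmund operators follow from the mere statement of the scalar A${}_2$ theorem.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

Fix $1<p<\infty$. For a cube $Q\subset\R^d$ write $m_Qf=\fint_Qf$ and $\|f\|_{r,Q}=(m_Q|f|^r)^{1/r}$. An $n\times n$ matrix weight $W$ is a locally integrable matrix function that is positive definite a.e., and $L^p(W)$ carries the norm $\|W^{1/p}\vec f\|_{L^p}$. We call $W$ an A${}_p$ weight if
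\[
\Ap{W}=\sup_Q\fint_Q\Big(\fint_Q\|W^{\frac1p}(x)W^{-\frac1p}(y)\|^{p'}dy\Big)^{\frac p{p'}}dx<\infty .
\]
For $n=1$ this is Muckenhoupt's condition. Given $m\times m$ matrix weights $U,V$ and an $m\times m$ matrix function $B$, put
\[
\|B\|_{\BMO_{V,U}}^p=\sup_Q\fint_Q\Big(\fint_Q\|V^{\frac1p}(x)(B(x)-B(y))U^{-\frac1p}(y)\|^{p'}dy\Big)^{\frac p{p'}}dx .
\]
When $U$ and $V$ are A${}_p$ weights, the finiteness of this quantity is the matrix form of Bloom's BMO condition; see \cite[Section 4]{IPT}.

Two weight bounds for the commutator $[M_b,T]=M_bT-TM_b$ go back to Bloom \cite{B} for the Hilbert transform, and were established for all Calder\'on--Zygmund operators (CZOs) in \cite{HLW}. Isralowitz, Pott and Treil \cite[Theorem 1.1 and Lemma 1.3]{IPT} showed that the kernel plays no role. If a linear operator $T$ satisfies $\|T\otimes\I_{2m}\|_{L^p(W)\to L^p(W)}\le\psi(\Ap{W})$ for all \emph{matrix} A${}_p$ weights, then
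\begin{equation}\label{IPTbound}
\|[M_B,T\otimes\I_m]\|_{L^p(U)\to L^p(V)}\le\psi\big(C(\Ap{U}+\Ap{V})\big)\,\|B\|_{\BMO_{V,U}} .
\end{equation}
For lower bounds see \cite{IPT,LLSW}.

This hypothesis involves matrix weights even when $m=1$, and matrix bounds are worse than scalar ones. For CZOs the scalar exponent is $p^\sharp=\max\{1,\frac1{p-1}\}$ \cite{H}. The matrix exponent is $1+\frac1{p(p-1)}$ \cite{NPTV,CIM}, and it cannot be lowered \cite{DPTV,JQWX,BYY}. On the qualitative side, Laukkarinen and Lorist \cite{LL} recently showed that sparse domination implies convex body domination and that, away from the endpoints, weighted inequalities imply sparse domination. Their work gives a qualitative passage from scalar weights to matrix weights and commutators, and we claim no novelty for that passage. Our purpose is to determine its exact cost.

Say that a linear operator $T$ on $L^2(\R^d)$ has \emph{scalar modulus} $\phi$, where $\phi$ is nondecreasing, if
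\[
\|T\|_{L^2(w)\to L^2(w)}\le\phi(\Atwo{w})\qquad\text{for all scalar A${}_2$ weights } w .
\]
By extrapolation \cite{DGPP}, scalar A${}_{p_0}$ bounds for any one $p_0$ give a scalar modulus. Set
\[
\gamma_p=\min\Big\{\frac1{p'},\frac1{p(p-1)}\Big\}.
\]
The constants in our upper bounds depend only on $d$, $p$ and the size of the matrices.

\begin{thm}\label{Comm}
Let $T$ have scalar modulus $\phi$, let $U,V$ be $m\times m$ matrix A${}_p$ weights, and let $K=\Ap{U}+\Ap{V}$. Then for every $m\times m$ symbol $B$,
\[
\|[M_B,T\otimes\I_m]\|_{L^p(U)\to L^p(V)}\le C\,K^{\gamma_p-\frac1p}\,\phi\big(CK^{p^\sharp}\big)\,\|B\|_{\BMO_{V,U}} .
\]
\end{thm}

Here $\gamma_p\le1/p$, with equality only for $p=2$. Thus for $p=2$, up to constants, \eqref{IPTbound} holds with the scalar modulus in place of the matrix one. Theorem \ref{Comm} will follow from our second result.

\begin{thm}\label{Matrix}
If $T$ has scalar modulus $\phi$, then for every $n\times n$ matrix A${}_p$ weight $W$,
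\[
\|T\otimes\I_n\|_{L^p(W)\to L^p(W)}\le C\,\Ap{W}^{\gamma_p}\,\phi\big(C\Ap{W}^{p^\sharp}\big).
\]
\end{thm}

The factor $\phi(C\Ap{W}^{p^\sharp})$ is the one produced by sharp scalar extrapolation, so matrix weights cost only $\Ap{W}^{\gamma_p}$. Since $p^\sharp+\gamma_p=1+\frac1{p(p-1)}$, the case $\phi(t)=Ct$ extends the sharp CZO bounds to every operator with a linear A${}_2$ bound. As another example, a product of $N$ CZOs has norm $\lesssim\Atwo{W}^{N+1/2}$ on $L^2(W)$, whereas multiplying the sharp bounds of the factors gives the exponent $3N/2$.

Neither theorem can be improved for any power $\phi$.

\begin{thm}\label{Sharp}
Let $1<p<\infty$ and $\alpha\ge\frac12$. There is an operator $T$ with scalar modulus $Ct^\alpha$ such that, for arbitrarily large $K$, there are scalar weights $u,v$, a nonconstant scalar symbol $b\in\BMO_{v,u}$ and a $2\times2$ matrix weight $W$ with $\Ap{u}+\Ap{v}+\Ap{W}\lesssim K$ and
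\begin{align*}
\|[M_b,T]\|_{L^p(u)\to L^p(v)}&\gtrsim K^{\gamma_p-\frac1p+\alpha p^\sharp}\|b\|_{\BMO_{v,u}},\\
\|T\otimes\I_2\|_{L^p(W)\to L^p(W)}&\gtrsim K^{\gamma_p+\alpha p^\sharp}.
\end{align*}
If $\alpha<\frac12$, every operator with scalar modulus $Ct^\alpha$ is a multiplication operator.
\end{thm}

The existence of a scalar modulus is also necessary for any estimate of the form \eqref{IPTbound}.

\begin{prop}\label{Nec}
Let $T$ be bounded on $L^2$. Suppose that $\|[M_b,T]\|_{L^p(w)\to L^p(w)}\le\psi(\Ap{w})$, with $\psi$ nondecreasing, for all scalar A${}_p$ weights $w$ and all indicator functions $b$. Then $T$ has a scalar modulus.
\end{prop}

We will deduce Theorem \ref{Matrix} from an estimate in which no matrices appear. Lemma \ref{Diag} below splits $T=M_\vartheta+T_0$ into a bounded multiplication operator and an off-diagonal part.

\begin{thm}\label{Kernel}
Let $T$ have scalar modulus $\phi$. Let $1<p<2$ and $1\le K\le K'$, or let $p=2$ and $1\le K=K'$. Put $s=p(1+1/K)$ and $t=p'(1+1/K')$. For a measurable kernel $\kappa(x,y)=\sum_{l=1}^n\Phi_l(x)\Psi_l(y)$ let
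\[
\Gamma=\sup_Q\Big(\fint_Q\Big(\fint_Q|\kappa(x,y)|^t\,dy\Big)^{\frac st}dx\Big)^{\frac1s}.
\]
Then
\[
\Big\|\sum_{l=1}^nM_{\Phi_l}T_0M_{\Psi_l}\Big\|_{L^p\to L^p}\le C_{d,p,n}\,(K/K')^{\frac1{p'}}\,\phi(C_{d,p,n}K')\,\Gamma .
\]
\end{thm}

Applied to the entries of $V^{1/p}(x)(B(x)-B(y))U^{-1/p}(y)$, this also gives power bump conditions for commutators with arbitrary matrix weights. Compare \cite[Proposition 1.7]{IPT}, which treats CZOs.

Let us explain why sparse domination with a single constant does not suffice. For $\Atwo{W}\approx L$ one uses convex body forms with $L^{1+1/L}$ averages, and these can have norm of order $L^{3/2}$. The operator $f\mapsto L^{\alpha-1/2}\one_{[1/2,1]}\int_0^{2^{-L}}f$ has scalar modulus $Ct^\alpha$, but its sparse constant for such averages is at least of order $L^{\alpha-1/2}$. The product is $L^{\alpha+1}$, while the truth is $L^{\alpha+1/2}$. We therefore estimate $L$ generations of a stopping time at once. A random Riesz product encodes all of them in one pair of scalar test functions, to which the hypothesis is applied with one A${}_2$ weight.

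Several ingredients are borrowed. The block weight in Section \ref{UB} is from \cite{IPT}, and the change of basis on each stopping cube is the idea behind convex body domination \cite{NPTV}. Lemma \ref{Diag} is an averaging argument of Johnson--Parrott type \cite{JP}, and Lemma \ref{Scalar} is in the spirit of Neugebauer's insertion of A${}_p$ weights \cite{N}. Weights and symbols built on Cantor sets, similar to those of Section \ref{LB}, are used in \cite{BYY}.

Section \ref{ScalarSec} contains the scalar estimates and the proof of Proposition \ref{Nec}. The main estimate is in Section \ref{BlockSec}. Theorems \ref{Kernel}, \ref{Matrix} and \ref{Comm} are proved in Section \ref{UB}, and Theorem \ref{Sharp} in Section \ref{LB}. All operator norms are computed on the dense class of bounded, compactly supported functions on whose supports the weights, their inverses and the symbols are bounded.

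\section{Scalar weighted estimates}\label{ScalarSec}

Write $\ip fg=\int fg$. Let $M$ be the uncentered maximal operator over cubes, and $M_rf=M(|f|^r)^{1/r}$.

\begin{lm}\label{Diag}
Let $T$ be bounded on $L^2$. There is $\vartheta$ with $\|\vartheta\|_\infty\le\|T\|_{L^2\to L^2}$ such that $T_0=T-M_\vartheta$ satisfies, for compactly supported $f,g\in L^2$,
\begin{equation}\label{offdiag}
|\ip{T_0f}g|\le4\sup_{E\subset\R^d}|\ip{T(f\one_E)}{g\one_{E^c}}| .
\end{equation}
\end{lm}

\begin{proof}
Let $D_N=\sum_I\one_IT\one_I$, summed over the dyadic cubes of side $2^{-N}$. Then $\|D_N\|\le\|T\|$, so a subsequence converges in the weak operator topology. The limit commutes with the indicator of every dyadic cube, hence with $L^\infty$, and so it is a multiplication operator $M_\vartheta$. Let $E$ be the union of a random set of these cubes, each chosen independently with probability $\frac12$. Then $\ip{(T-D_N)f}g=4\,\E\ip{T(f\one_E)}{g\one_{E^c}}$, and \eqref{offdiag} follows in the limit.
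\end{proof}

\begin{proof}[Proof of Proposition \ref{Nec}]
Since $\one_{E^c}T\one_E=-\one_{E^c}[M_{\one_E},T]$, Lemma \ref{Diag} bounds the norm of $T$ on $L^p(w)$ by $\|T\|_{L^2\to L^2}+4\psi(\Ap{w})$. Now extrapolate to $p=2$.
\end{proof}

From here until the end of Section \ref{UB}, $T$ has scalar modulus $\phi$. Its transpose has the same modulus, and \eqref{offdiag} is symmetric. So everything proved for $T_0$ also holds for its transpose.

\begin{lm}\label{Scalar}
Let $L\ge1$ and $r=1+1/L$. If $u,v$ are bounded and compactly supported, and $M_rv\le1$ on $\{u\ne0\}$, then
\[
|\ip{T_0u}v|\lesssim L^{-1/2}\phi(CL)\,\|u\|_{L^1}^{1/2}\Big(\int|v|\,M_ru\Big)^{1/2}.
\]
\end{lm}

\begin{proof}
By \eqref{offdiag} we may replace $T_0$ by $T$ and assume $uv=0$. We may also assume that $u$ is not a.e.\ zero. Put
\[
\sigma=|u|+L^{-1}M_ru,\qquad\rho=1+|v|+L^{-1}M_rv,\qquad w=\rho/\sigma .
\]
The Coifman--Rochberg inequality \cite{CR} states that $m_R(M_rf)\le C_d\,r'\inf_RM_rf$ for every cube $R$. Hence
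\[
m_R\sigma\lesssim\inf_RM_ru,\qquad m_R\rho\lesssim1+\inf_RM_rv .
\]

We claim that $\Atwo{w}\lesssim L$. Suppose first that $u$ does not vanish a.e.\ on $3R$. Then $m_R\rho\lesssim m_{3R}\rho\lesssim1$, so $m_Rw\lesssim L/\inf_RM_ru$. Also $m_Rw^{-1}\le m_R\sigma\lesssim\inf_RM_ru$. Suppose next that $u=0$ a.e.\ on $3R$. Then $\sigma$ is comparable to a constant on $R$, and $\rho\ge L^{-1}(1+\inf_RM_rv)$ on $R$. In both cases $m_Rw\cdot m_Rw^{-1}\lesssim L$.

On $\{u\ne0\}$ we have $w\le2/|u|$, so $\|u\|_{L^2(w)}^2\le2\|u\|_{L^1}$. On $\{v\ne0\}$ we have $w^{-1}\le M_ru/(L|v|)$, so $\|v\|_{L^2(w^{-1})}^2\le L^{-1}\int|v|M_ru$. Apply the hypothesis with the weight $w$.
\end{proof}

\section{The block estimate}\label{BlockSec}

\subsection{Whitney layers}\label{Layers}
The Whitney cubes of a bounded open set $\Omega$ are the maximal dyadic cubes $P$ whose closed dilate $100P$ lies in $\Omega$. They partition $\Omega$, and $202P$ meets $\Omega^c$. Put $P^*=5P$. On $P^*$ the $\ell^\infty$ distance to $\Omega^c$ lies between $47\ell(P)$ and $103\ell(P)$. Hence the side lengths of Whitney cubes $P,P_1$ with $P^*\cap P_1^*\ne\emptyset$ differ by a factor of at most $2$, and the cubes $P^*$ have bounded overlap. Two cubes \emph{touch} if their closures meet. Each Whitney cube $P$ touches boundedly many Whitney cubes (itself included), and they all lie in $P^*$.

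Start from an open cube $\Omega_0$ centered at the origin. Given $\Omega_j$, let $\cS_j$ be its set of Whitney cubes. Suppose that each $P\in\cS_j$ is assigned a list $\cF_P$ of at most $N_0$ bounded nonnegative functions. Define
\[
\Omega_{j+1}=\bigcup_{P\in\cS_j}\ \bigcup_{\nu\in\cF_P}\big\{x\in\operatorname{int}P^*: M(\nu\one_{P^*})(x)>C_0\,m_{P^*}\nu\big\}\subset\Omega_j .
\]
Constants in this section may depend on $d$ and $N_0$. If $C_0$ is large, the weak $(1,1)$ inequality gives
\begin{equation}\label{sparse}
|\Omega_{j+1}\cap P|\le10^{-3d}|P|,\qquad P\in\cS_j .
\end{equation}
Every $Q\in\cS_{j+1}$ lies in some $P\in\cS_j$, and we call it a \emph{child} of $P$. By \eqref{sparse}, $202Q\subset\operatorname{int}P^*$, and $202Q$ contains a point outside $\Omega_{j+1}$. Consequently every $\nu\in\cF_P$ is \emph{stable on $P$}, meaning that
\begin{equation}\label{stable}
\nu\le C_1m_{P^*}\nu\ \text{ a.e.\ on }P\setminus\Omega_{j+1},\qquad m_{Q^*}\nu\le C_1m_{P^*}\nu\ \text{ for all children }Q .
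\end{equation}
The sets $P\setminus\Omega_{j+1}$ are disjoint. So for $1\le q<a<\infty$ the maximal theorem gives
\begin{equation}\label{carleson}
\sum_j\sum_{P\in\cS_j}|P|\,\|f\|_{q,P^*}^a\le2\int(M_qf)^a\le\frac{C_{d,a}}{a-q}\,\|f\|_{L^a}^a .
\end{equation}

An \emph{edge} of generation $j$ is an ordered pair $e=(P,P')$ of touching cubes of $\cS_j$. Define
\[
\Lambda_e(f,g)=\ip{T_0(f\one_P)}{g\one_{P'}}-\sum_{(Q,Q')}\ip{T_0(f\one_Q)}{g\one_{Q'}},
\]
where the sum is over the edges of generation $j+1$ with $Q\subset P$ and $Q'\subset P'$. This is a bounded form on $L^2\times L^2$. Passing to the transpose of $T_0$ simply reverses the edges. If $\operatorname{st}Q'$ denotes the union of the cubes of $\cS_{j+1}$ that touch $Q'$, then
\begin{equation}\label{Lambda}
\Lambda_e(f,g)=\ip{T_0(f\one_P)}{g\one_{P'\setminus\Omega_{j+1}}}+\sum_{Q'\text{ child of }P'}\ip{T_0(f\one_{P\setminus\operatorname{st}Q'})}{g\one_{Q'}} .
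\end{equation}
Let $f,g\in L^2$ have compact support. If $\Omega_0$ is large, their supports are covered by the $2^d$ mutually touching cubes of $\cS_0$ at the origin. Since $|\Omega_j|\to0$, telescoping gives
\begin{equation}\label{telescope}
\ip{T_0f}g=\sum_{j\ge0}\ \sum_{e\text{ of generation }j}\Lambda_e(f,g).
\end{equation}

For an arbitrary cube $R$, let $j(R)$ be the largest $j$ such that $R\subset\Omega_j$ and any two cubes of $\cS_j$ meeting $R$ touch. Put $j(R)=-1$ if there is no such $j$. If $R$ meets $P\in\cS_j$, then
\begin{equation}\label{gen}
j\le j(R)\ \Longrightarrow\ R\subset P^*,\qquad\quad j>j(R)\ \Longrightarrow\ \ell(P)\le2\ell(R)\text{ and }P\subset5R .
\end{equation}
The first implication is clear. For the second, suppose $\ell(R)<\ell(P)/2$. Then $R\subset P^*$, so all cubes of $\cS_j$ meeting $R$ have side larger than $\ell(R)$. Dyadic cubes that do not touch are separated by at least the smaller side length, and so $j(R)\ge j$.

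\subsection{An exponential estimate}
A family $\cR$ of cubes is \emph{sparse} if there are disjoint sets $E_R\subset R$ with $|R|\le2|E_R|$. For such a family put
\[
N_j=\sum_{R\in\cR:\ j(R)=j}\one_R .
\]

\begin{lm}\label{Exp}
Let $\nu$ be stable on every cube of every $\cS_j$. There are constants $c>0$ and $C_2\ge1$ such that, for every sparse family $\cR$, every $Q\in\cS_{j_0}$ and every finite set $A$ of integers $\ge j_0$,
\[
\int_Q\exp\Big(c\sum_{j\in A}N_j\Big)\nu\le C_2^{|A|}\int_{Q^*}\nu .
\]
\end{lm}

\begin{proof}
For $P\in\cS_j$ let $\widetilde N_P=\sum\one_{5R}$, summed over the $R\in\cR$ that meet $P$ and have $j(R)=j$. By \eqref{gen}, these cubes lie in $P^*$. Moreover $N_j\le\widetilde N_P$ on $P$, and $\sup_{P_1}N_j\le\inf_{P_1}\widetilde N_P$ for each child $P_1$ of $P$. For $h\ge0$ and $a\ge2$,
\[
\int h\widetilde N_P\lesssim\sum_R\int_{E_R}Mh\le\int_{P^*}Mh\lesssim a\,|P|^{1/a}\|h\|_{L^{a'}} .
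\]
Thus $\|\widetilde N_P\|_{L^a}\lesssim a|P|^{1/a}$, and $\int_Pe^{c\widetilde N_P}\lesssim|P|$ for small $c$.

We now induct on $|A|$, for all $j_0$ and $Q$ simultaneously. The case $A=\emptyset$ is trivial. Otherwise let $j=\min A$, and let $P\in\cS_j$ with $P\subset Q$. The functions $N_i$ with $i>j$ vanish outside $\Omega_{j+1}$. By the induction hypothesis on the children $P_1$ of $P$, and by \eqref{stable},
\begin{align*}
\int_P\exp\Big(c\sum_{i\in A}N_i\Big)\nu
&\le\int_{P\setminus\Omega_{j+1}}e^{c\widetilde N_P}\nu+C_2^{|A|-1}\sum_{P_1}\inf_{P_1}e^{c\widetilde N_P}\int_{P_1^*}\nu\\
&\lesssim C_2^{|A|-1}\,m_{P^*}\nu\int_Pe^{c\widetilde N_P}\lesssim C_2^{|A|-1}\int_{P^*}\nu .
\end{align*}
The cubes $P^*$ lie in $Q^*$ and have bounded overlap, and the integrand equals $\nu$ outside $\Omega_j$. Summing over $P$ closes the induction if $C_2$ is large.
\end{proof}

\subsection{Many generations at once}
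Fix an integer $L\ge2$ and let $r=1+1/L$. Call a bounded function $g$ \emph{tame} on $P'\in\cS_j$ if $|g|\le1$ a.e.\ on $P'\setminus\Omega_{j+1}$ and $\|g\|_{r,Q'}\le1$ for every child $Q'$ of $P'$. By \eqref{stable}, if $|g|^r\one_{P'}$ is stable on $P'$, then $g$ becomes tame after division by $C\|g\|_{r,P'}$.

\begin{prop}\label{Block}
Let $Q\in\cS_{j_0}$, and let $\cB$ be a set of edges $e=(P,P')$ with $P\subset Q$ and generations in $[j_0,j_0+L)$. Let $\mu\ge0$ be bounded, and suppose that $\nu=\mu^r$ is stable on every cube of every $\cS_j$ and that $m_{Q^*}\nu\le1$. For $e\in\cB$ let $g_e$ be tame on $P'$, and let $\beta_e$ be a function such that $\beta_e\mu$ is bounded. Assume that either
\begin{itemize}
\item[(a)] $|\beta_e|\le1$ for all $e$, or
\item[(b)] $\sum_{e\in\cB}\int_P|\beta_e|^\varrho\nu\le L|Q|$ for some $\varrho>2$, and $L$ is large in terms of $\varrho$.
\end{itemize}
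Then
\[
\sum_{e\in\cB}|\Lambda_e(\beta_e\mu,g_e)|\lesssim\phi(CL)\,|Q| ,
\]
where in case (b) the implied constant also depends on $\varrho$.
\end{prop}

\begin{proof}
\emph{Step 1: reductions.} We may assume that $\cB$ is finite. After splitting it into boundedly many parts, we may assume that each $P$ is the first cube of at most one edge. Let $\beta_j=\sum\beta_e\one_P$, summed over the edges of generation $j$. We will prove that if the $\beta_j$ are real, $|\beta_j|\le1$, and
\begin{equation}\label{support}
\sum_j\int_{\{\beta_j\ne0\}}\nu\le5^d\,\theta L|Q|\qquad\text{for some }0<\theta\le1,
\end{equation}
then
\begin{equation}\label{claim}
\Big|\sum_{e\in\cB}\Lambda_e(\beta_e\mu,g_e)\Big|\lesssim\phi(CL)\,|Q|\,\Big(\theta^{1-1/L}\log\frac3\theta\Big)^{1/2}.
\end{equation}
Multiplying each $g_e$ by a unimodular constant moves the absolute value inside the sum. Complex $\beta_e$ are split into real and imaginary parts. Since \eqref{support} always holds with $\theta=1$, we obtain (a).

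In case (b), the part of $\beta_e$ where $|\beta_e|\le1$ is covered by (a). For $l\ge1$, the part where $2^{l-1}<|\beta_e|\le2^l$ satisfies \eqref{support} with $\theta=2^{-(l-1)\varrho}$. Apply \eqref{claim} to this part divided by $2^l$. The resulting series in $l$ converges uniformly in large $L$, because $\varrho>2$.

\smallskip
\emph{Step 2: a Riesz product.} For a nonempty set $A\subset\{j_0,\dots,j_0+L-1\}$, let $Y_A$ be the set of $y\in Q$ for which $\{j:\beta_j(y)\ne0\}=A$. Fix $A$ until Step 5.

To the cubes $P$ of all the layers attach independent, uniformly distributed variables $\varepsilon_P\in\{-1,1\}$ and $\zeta_P\in\{0,2\}$. Let $\varepsilon_j$ and $\zeta_j$ be the functions equal to $\varepsilon_P$ and $\zeta_P$ on $P\in\cS_j$, and equal to $1$ outside $\Omega_j$. On $Q'\in\cS_{j+1}$, let $\chi_j$ be the indicator of the event that $\zeta_{j+1}=0$ on $\operatorname{st}Q'$, divided by the probability of this event. Outside $\Omega_{j+1}$ let $\chi_j=1$. Then $\chi_j\lesssim1$. Define
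\[
u=\one_{Y_A}\,\mu\prod_{j\in A}(1+\varepsilon_j\beta_j)\,\zeta_{j+1},\qquad
v=\sum_{j\in A}v_j,\qquad v_j=\chi_j\sum_{e}\varepsilon_P\,g_e\one_{P'},
\]
where the last sum is over the $e=(P,P')\in\cB$ of generation $j$. We have $0\le u\le4^{|A|}\mu$ and $\E u=\one_{Y_A}\mu$. Since $|A|\le L$, it follows that
\begin{equation}\label{usize}
u^r\le16^{|A|}\nu,\qquad\E u^r\le4\,\one_{Y_A}\nu .
\end{equation}

Let $j\in A$ and $P\in\cS_j$. By independence,
\[
\E[\varepsilon_P\chi_j(x)u(y)]=(\one_{Y_A\cap P}\,\beta_j\mu)(y)\ \E[\chi_j(x)\zeta_{j+1}(y)] .
\]
The last expectation is $0$ if $x$ and $y$ lie in touching cubes of $\cS_{j+1}$, and it is $1$ otherwise. The function $\chi_j$ is constant on each child of $P'$ and on $P'\setminus\Omega_{j+1}$. Comparing with \eqref{Lambda}, we get
\begin{equation}\label{rep}
\sum_{e\in\cB}\Lambda_e(\one_{Y_A}\beta_e\mu,g_e)=\E\ip{T_0u}v .
\end{equation}

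\smallskip
\emph{Step 3: the size of $v$.} By tameness, $\int_{P'}|v_j|^r\lesssim|P'|$ for $P'\in\cS_j$. Every cube $P'$ that occurs lies in a cube of $\cS_{j_0}$ touching $Q$. So \eqref{sparse} gives $\|v\|_{L^1}\lesssim|Q|$.

Let $R$ be a cube containing a point $y$ with $u(y)\ne0$, and let $j\in A$. If $j<j(R)$, then the cube of $\cS_{j+1}$ containing any $x\in R$ touches the one containing $y$. As $\zeta_{j+1}(y)\ne0$, we find that $v_j=0$ on $R$. If $j=j(R)$, the cubes of $\cS_{j+1}$ meeting $R$ lie in $5R$, so $\int_R|v_j|^r\lesssim|R|$ by tameness. If $j>j(R)$, the cubes of $\cS_j$ meeting $R$ have total measure $\lesssim2^{j(R)-j}|R|$, by \eqref{gen} and \eqref{sparse}. Hence
\begin{equation}\label{vsize}
\|v\|_{r,R}\lesssim\sum_{j\in A,\ j\ge j(R)}2^{(j(R)-j)/2}\lesssim1 .
\end{equation}
In particular $M_rv\lesssim1$ on $\{u\ne0\}$, so Lemma \ref{Scalar} applies to $u$ and a fixed multiple of $v$.

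\smallskip
\emph{Step 4: the integral $\int|v|M_ru$.} For every $\lambda>0$ we have $M_ru\le\lambda+\lambda^{1-r}M(u^r)$. The choice $\lambda=\theta2^{-L}$ gives
\begin{equation}\label{MrM}
\int|v|M_ru\lesssim\theta2^{-L}|Q|+\theta^{-1/L}\int|v|M(u^r).
\end{equation}
The function $M(u^r)$ is bounded a.e.\ by a dimensional multiple of $3^d$ sums $\sum_{R\in\cR}\one_R\,m_R(u^r)$ over sparse families (see \cite{LN}). We may assume that every $R\in\cR$ meets $\{u\ne0\}\subset Q$. Each such sum contributes $\sum_Rm_R|v|\int_Ru^r$ to the last integral in \eqref{MrM}.

If $j(R)<j_0$, then $\ell(R)\ge\ell(Q)/2$ by \eqref{gen}. By sparseness there are boundedly many such cubes of each dyadic order of size. For them, $\sum_Rm_R|v|\lesssim\sum_R|Q|/|R|\lesssim1$. For the other cubes we use \eqref{vsize}. The contribution is therefore at most a constant times
\[
\int u^r\Big(1+\sum_{l\ge0}2^{-l/2}N^{(l)}\Big),\qquad\text{where }N^{(l)}=\sum_{j\in A,\ j-l\ge j_0}N_{j-l}.
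\]
Put
\[
\pi_A=\theta^{|A|}(1+\theta)^{-L},\qquad\Theta_A=|A|\log(16C_2)+\log(1/\pi_A)\ge1 .
\]
Use $cN^{(l)}\le\Theta_A+e^{cN^{(l)}-\Theta_A}$, the pointwise bound in \eqref{usize}, and Lemma \ref{Exp}. This yields, for every value of the random variables,
\begin{equation}\label{entropy}
\int|v|M(u^r)\lesssim\Theta_A\int u^r+\pi_A|Q| .
\end{equation}

\smallskip
\emph{Step 5: summation.} Let $X_A$ denote the expectation of the right side of \eqref{MrM} after \eqref{entropy} is inserted. There are at most $2^L$ sets $A$, and
\[
\sum_{A\ne\emptyset}\pi_A=1-(1+\theta)^{-L}\le\theta L,\qquad\Theta_A\lesssim|A|\log\frac3\theta+\theta L .
\]
Also $\sum_A\int_{Y_A}\nu\lesssim|Q|$, and $\sum_A|A|\int_{Y_A}\nu\lesssim\theta L|Q|$ by \eqref{support}. With \eqref{usize}, these give
\[
\sum_AX_A\lesssim\theta^{1-1/L}\,L\log\frac3\theta\;|Q| .
\]
Finally, \eqref{rep}, Lemma \ref{Scalar} and the Cauchy--Schwarz inequality bound the left side of \eqref{claim} by a constant times
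\[
L^{-1/2}\phi(CL)\Big(\sum_A\int_{Y_A}\mu\Big)^{1/2}\Big(\sum_AX_A\Big)^{1/2}.
\]
Since $\int_Q\mu\lesssim|Q|$, this proves \eqref{claim}.
\end{proof}

\section{Upper bounds}\label{UB}

\subsection{Proof of Theorem \ref{Kernel}}
Normalize $\Gamma=1$. Take test functions with $\|f\|_{L^p}=\|g\|_{L^{p'}}=1$. We must estimate $\sum_l\ip{T_0(\Psi_lf)}{\Phi_lg}$. Setting $\Psi_l=0$ where $f=0$ and $\Phi_l=0$ where $g=0$ does not increase $\Gamma$, so we may assume that all these functions are bounded. Let $L=\lceil C_pK'\rceil$, with $C_p$ large, and let $r=1+1/L$.

Given a dyadic cube $P$, apply Auerbach's lemma to the span of the $\Phi_l$ in $L^s(P^*,dx/|P^*|)$. We obtain a basis $a_{P,i}$ of at most $n$ unit vectors, with biorthogonal functionals $a_{P,i}^*$ of norm one in $L^{s'}(P^*,dx/|P^*|)$. Put $b_{P,i}(y)=\fint_{P^*}\kappa(x,y)a_{P,i}^*(x)\,dx$, which is a linear combination of the $\Psi_l$. By the Minkowski and H\"older inequalities,
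\[
\|a_{P,i}\|_{s,P^*}\le1,\qquad\|b_{P,i}\|_{t,P^*}\le1 .
\]
For an edge $e=(P,P')$, bilinearity gives
\[
\sum_l\Lambda_e(\Psi_lf,\Phi_lg)=\sum_i\Lambda_e(b_{P,i}f,a_{P,i}g).
\]
We treat each index $i$ separately and drop it from the notation. By \eqref{telescope}, it suffices to choose the lists $\cF_P$ so that
\begin{equation}\label{goal}
\sum_e|\Lambda_e(b_Pf,a_Pg)|\lesssim(K/L)^{1/p'}\phi(CL).
\end{equation}

In both cases below we choose an exponent $q\in[1,p)$ with $p-q\gtrsim1/L$. By \eqref{carleson} and the pigeonhole principle, there is a residue class modulo $L$ with the following property. If $\mathcal J$ consists of $0$ and the nonnegative integers in this class, then
\begin{equation}\label{tops}
\sum_{j\in\mathcal J}\sum_{Q\in\cS_j}|Q|\,\|f\|_{q,Q^*}^p\lesssim1 .
\end{equation}
Here generation $0$ is handled by H\"older's inequality and bounded overlap. When $p=2$, we choose the class so that \eqref{tops} also holds for $g$.

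Let $(Q,Q')$ be an edge of generation $j_0\in\mathcal J$. Its \emph{block} consists of the edges $(P,P')$ with $P\subset Q$ and $P'\subset Q'$ whose generation is at least $j_0$ and less than the next element of $\mathcal J$. The blocks partition the set of edges, and each spans at most $L$ generations. If $\nu$ belongs to all the lists, then within a block
\begin{equation}\label{growth}
m_{P^*}\nu\le C_1^L\,m_{Q^*}\nu,\qquad m_{(P')^*}\nu\le C_1^L\,m_{(Q')^*}\nu .
\end{equation}

\smallskip
\emph{The case $p<2$.} Define $q$ and $q_1$ by
\begin{align*}
\frac1q&=\frac1r-\frac1t=\frac1p+\frac1{p'(K'+1)}-\frac1{L+1},\\
\frac1{q_1}&=\frac1r-\frac1s=\frac1{p'}+\frac1{p(K+1)}-\frac1{L+1}.
\end{align*}
If $C_p$ is large, then $q,q_1>1$, $p-q\gtrsim1/L$ and $p'-q_1\gtrsim1/K$. Let $\cF_{P'}$ consist of $\nu=|f|^q$ and the functions $|a_Pg|^r\one_{P'}$, where $P$ touches $P'$. Put $G_P=\|g\|_{q_1,P^*}$. By H\"older's inequality, $g_e=a_Pg/(CG_P)$ is tame on $P'$. Edges with $G_P=0$ contribute nothing and are omitted.

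Consider the block $\cB$ of $(Q,Q')$, and assume for the moment that $\|f\|_{q,Q^*}=1$. Let $\mu=\nu^{1/r}$. Let $\beta_e=G_Pb_Pf/\mu$ on $\{f\ne0\}$, and $\beta_e=0$ elsewhere. Where $f\ne0$ we have $|\beta_e|=G_P|b_P|\nu^{-1/t}$. Since $1-p'/t=1/(K'+1)\lesssim1/L$, H\"older's inequality and \eqref{growth} give
\[
\int_P|\beta_e|^{p'}\nu\lesssim G_P^{p'}\,|P|\,(m_{P^*}\nu)^{1/(K'+1)}\lesssim G_P^{p'}|P| .
\]
Apply Proposition \ref{Block}(b), with $\varrho=p'$, to a suitable constant multiple of the $\beta_e$. After undoing the normalization of $f$, we obtain
\[
\sum_{e\in\cB}|\Lambda_e(b_Pf,a_Pg)|\lesssim\phi(CL)\,L^{-1/p'}\,|Q|^{1/p}\|f\|_{q,Q^*}\Big(\sum_{e\in\cB}G_P^{p'}|P|\Big)^{1/p'}.
\]
By \eqref{carleson}, the sum of $G_P^{p'}|P|$ over all edges is $\lesssim K$. Summing over the blocks with H\"older's inequality and \eqref{tops} proves \eqref{goal}.

\smallskip
\emph{The case $p=2$.} Now $s=t$. Put $\tau=4/L$ and $q=(2-\tau)r$. For large $C_p$ we have $1\le q\le2-2/L$ and
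\[
\frac2s+\frac\tau q\le1-\frac1{K+1}+\frac4L\le\frac1r .
\]
Let every list contain $|f|^q$ and $|g|^q$. For each edge $(P,P')$, also put $(|a_P|^2|g|^\tau)^r\one_{P'}$ in $\cF_{P'}$ and $(|b_P|^2|f|^\tau)^r\one_P$ in $\cF_P$.

Consider the block $\cB$ of $(Q,Q')$, and normalize $\|f\|_{q,Q^*}=\|g\|_{q,(Q')^*}=1$. By H\"older's inequality, \eqref{growth} and $C_1^{L\tau}\lesssim1$, a fixed multiple of $|a_P|^2|g|^\tau$ is tame on $P'$. Likewise, a fixed multiple of $|b_P|^2|f|^\tau$ is tame on $P$. For $|\operatorname{Re}z|\le1$ define
\[
F_e(z)=\Lambda_e\Big(b_Pf\Big(\frac{|f|^{1-\tau}}{|b_P|}\Big)^z,\ a_Pg\Big(\frac{|a_P|}{|g|^{1-\tau}}\Big)^z\Big),
\]
where the two arguments are set to zero on $\{b_Pf=0\}$ and $\{a_Pg=0\}$, respectively. This function is bounded and continuous on the strip, and analytic inside it.

On $\operatorname{Re}z=1$ the two arguments are dominated by $|f|^{2-\tau}$ and $|a_P|^2|g|^\tau$. Proposition \ref{Block}(a), with $\mu=|f|^{2-\tau}$, allows a different $z$ for each edge. Hence
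\[
\sum_{e\in\cB}\ \sup_{\operatorname{Re}z=1}|F_e(z)|\lesssim\phi(CL)|Q| .
\]
On $\operatorname{Re}z=-1$ the arguments are dominated by $|b_P|^2|f|^\tau$ and $|g|^{2-\tau}$. The same proposition, applied to the transpose with the cube $Q'$ and $\mu=|g|^{2-\tau}$, gives the same bound on this line. The three lines lemma now bounds $\sum_e|F_e(0)|$. After undoing the normalization,
\[
\sum_{e\in\cB}|\Lambda_e(b_Pf,a_Pg)|\lesssim\phi(CL)\,|Q|\,\|f\|_{q,Q^*}\|g\|_{q,(Q')^*}.
\]
Since $K\approx L$, the Cauchy--Schwarz inequality and \eqref{tops} give \eqref{goal}. \qed

\subsection{Proof of Theorem \ref{Matrix}}
We use the following standard facts (see \cite{G,CIM}). The weight $W^{-p'/p}$ is an A${}_{p'}$ weight with characteristic comparable to $\Ap{W}^{1/(p-1)}$. The scalar weights $|W^{1/p}\vec e\,|^p$ have A${}_p$ characteristic $\lesssim\Ap{W}$. For every cube $Q$ there are positive definite reducing matrices with
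\[
|\cW_Q\vec e\,|\approx\|W^{\frac1p}\vec e\,\|_{p,Q},\qquad|\cW'_Q\vec e\,|\approx\|W^{-\frac1p}\vec e\,\|_{p',Q},\qquad\|\cW_Q\cW_Q'\|\lesssim\Ap{W}^{1/p}.
\]
Finally, a scalar A${}_p$ weight satisfies $\|w\|_{1+c/\Ap{w},Q}\le2m_Qw$, with $c$ dimensional \cite{HPR}.

Let $p\le2$. Take $K=C\Ap{W}$ and $K'=C\Ap{W}^{1/(p-1)}$ with $C$ large, and let $s,t$ be as in Theorem \ref{Kernel}. We have
\[
\|W^{\frac1p}(x)W^{-\frac1p}(y)\|\le\|W^{\frac1p}(x)\cW_Q^{-1}\|\,\|\cW_Q\cW_Q'\|\,\|W^{-\frac1p}(y)(\cW_Q')^{-1}\| .
\]
By the reverse H\"older inequality applied to the columns, the first and last factors have bounded $L^s$ and $L^t$ averages over $Q$, respectively. Thus each entry $\kappa$ of $W^{1/p}(x)W^{-1/p}(y)$ has $\Gamma\lesssim\Ap{W}^{1/p}$. Since $(K/K')^{1/p'}=\Ap{W}^{1/p'-1/p}$, Theorem \ref{Kernel} yields
\[
\|T_0\otimes\I_n\|_{L^p(W)\to L^p(W)}\lesssim\Ap{W}^{1/p'}\phi\big(C\Ap{W}^{1/(p-1)}\big).
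\]
The operator $M_\vartheta$ has norm at most $\phi(1)$, so the case $p\le2$ is proved. For $p>2$, apply this case to the adjoint of $T$ on $L^{p'}(W^{-p'/p})$. The result is the bound $\Ap{W}^{1/(p(p-1))}\phi(C\Ap{W})$. \qed

\subsection{Proof of Theorem \ref{Comm}}
Following \cite{IPT}, for $\lambda>0$ let
\[
\Phi=\begin{pmatrix}V^{\frac1p}&\lambda V^{\frac1p}B\\0&U^{\frac1p}\end{pmatrix},\qquad W_\lambda=(\Phi^*\Phi)^{p/2}.
\]
Then $\Phi$ differs from $W_\lambda^{1/p}$ by a unitary factor on the left. The nonzero blocks of $\Phi(x)\Phi(y)^{-1}$ are
\[
V^{\frac1p}(x)V^{-\frac1p}(y),\qquad U^{\frac1p}(x)U^{-\frac1p}(y),\qquad\lambda V^{\frac1p}(x)(B(x)-B(y))U^{-\frac1p}(y).
\]
The upper right block of $\Phi(T\otimes\I_{2m})\Phi^{-1}$ is $\lambda V^{1/p}[M_B,T\otimes\I_m]U^{-1/p}$. Therefore
\begin{equation}\label{blockweight}
\begin{gathered}
\Ap{W_\lambda}\lesssim\Ap{U}+\Ap{V}+\lambda^p\|B\|_{\BMO_{V,U}}^p,\\
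\lambda\,\|[M_B,T\otimes\I_m]\|_{L^p(U)\to L^p(V)}\le\|T\otimes\I_{2m}\|_{L^p(W_\lambda)\to L^p(W_\lambda)}.
\end{gathered}
\end{equation}
We may assume $0<\|B\|_{\BMO_{V,U}}<\infty$. Choose $\lambda=K^{1/p}/\|B\|_{\BMO_{V,U}}$ and apply Theorem \ref{Matrix}. \qed

\section{Sharpness}\label{LB}

We prove Theorem \ref{Sharp}. If $\alpha<\frac12$, letting $L\to\infty$ in Lemma \ref{Scalar} gives $T_0=0$. So let $\alpha\ge\frac12$. We first take $d=1$ and $p\le2$.

Let $\mathcal I_0=\{[0,1]\}$. Let $\mathcal I_{j+1}$ consist of the leftmost and rightmost sixteenths, $I_-$ and $I_+$, of the intervals $I\in\mathcal I_j$. Write $E_j=\bigcup\mathcal I_j$, and let $\delta(x)$ be the distance from $x$ to the Cantor set $\bigcap_jE_j$. For a large integer $L$ put $K=L^{p-1}\le L$ and
\[
S_Lf=\sum_{j=0}^{L-1}\sum_{I\in\mathcal I_j}\frac{\one_{I_+}}{|I|}\int_{I_-\cap E_{j+L}}f,\qquad T_L=L^{\alpha-1}S_L .
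\]

\subsection{The scalar modulus}
The operator $S_L$ is dominated by $\mathcal Af=\sum_{j<L}\sum_{I\in\mathcal I_j}\one_I\,m_If$. Let $w\in\mathrm A_2$ and $\sigma=w^{-1}$. By the testing theorem for positive dyadic operators \cite{NTV,LSU}, the norm of $\mathcal A$ on $L^2(w)$ is comparable to the least $\mathfrak T$ such that
\[
\Big\|\sum_{I\subset R}\one_I\,m_I\sigma\Big\|_{L^2(w)}^2\le\mathfrak T^2\sigma(R)\qquad\text{for all dyadic }R,
\]
and the same holds with $w$ and $\sigma$ interchanged. Here and in the next display, sums run over the intervals occurring in $\mathcal A$. The left side is at most
\[
2\sum_{I\subset R}m_I\sigma\sum_{I'\subset I}w(I')\,m_{I'}\sigma\lesssim\Atwo{w}\sum_{I\subset R}\sigma(I)\le L\Atwo{w}\,\sigma(R).
\]
So $\|S_L\|_{L^2(w)\to L^2(w)}\lesssim(L\Atwo{w})^{1/2}$. On the other hand $|I\cap E_{j+L}|=8^{-L}|I|$, so $\|S_L\|_{L^2\to L^2}\le L\,8^{-L/2}\lesssim2^{-L}$.

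For $\epsilon=c/\Atwo{w}$ the reverse H\"older inequality gives $\Atwo{w^{1+\epsilon}}\lesssim\Atwo{w}$. Stein--Weiss interpolation between $L^2$ and $L^2(w^{1+\epsilon})$ therefore yields
\[
\|T_L\|_{L^2(w)\to L^2(w)}\lesssim L^{\alpha-\frac12}\Atwo{w}^{\frac12}\exp\big(-cL/\Atwo{w}\big)\lesssim\Atwo{w}^\alpha ,
\]
uniformly in $L$.

\subsection{The weights and the symbol}
For $0<\epsilon\le\frac14$ let $w_\epsilon=\delta^{-3/4+\epsilon}$. Summing over the gaps of the Cantor set gives
\begin{equation}\label{cantor}
w_\epsilon(I)\approx\epsilon^{-1}|I|^{1/4+\epsilon},\qquad I\in\mathcal I_j .
\end{equation}
It follows that $m_Jw_\epsilon\lesssim\epsilon^{-1}|J|^{-3/4+\epsilon}$ for every interval $J$. On $J$, either $\delta\le2|J|$ or $\delta$ is comparable to a constant. Hence $[w_\epsilon]_{\mathrm A_1}\lesssim1/\epsilon$.

Take $v=w_{1/K}$, and define $u$ by $u^{-p'/p}=w_{1/L}$. Then $\Ap{v}\lesssim K$ and $\Ap{u}\lesssim L^{p-1}=K$. Put
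\[
\eta=\frac1{pK}+\frac1{p'L}\approx\frac1K,\qquad a=\frac34-\eta\ge\frac12 .
\]
Let $b$ be the continuous nondecreasing function that is constant on each side of $[0,1]$, is affine on the gaps, and increases by $|I|^a$ across each $I\in\mathcal I_j$. It exists because $2\cdot16^{-a}\le\frac12$. It satisfies $|b(x)-b(y)|\lesssim|x-y|^a$, and $b(x)-b(y)\ge\frac12|I|^a$ for $x\in I_+$ and $y\in I_-$. Therefore
\[
\|b\|_{\BMO_{v,u}}\lesssim\sup_J|J|^a(m_Jw_{1/K})^{\frac1p}(m_Jw_{1/L})^{\frac1{p'}}\lesssim K^{\frac1p}L^{\frac1{p'}}=K^{\frac2p}.
\]

\subsection{The lower bounds}
The commutator $[M_b,T_L]$ has a nonnegative kernel, so by monotone convergence we may test it on $f=w_{1/L}\one_{[0,1]}$ and $g=w_\eta\one_{[0,1]}$. We have
\[
\|f\|_{L^p(u)}^p=\|g\|_{L^{p'}(v^{-p'/p})}^{p'}=w_{1/L}([0,1])\approx L .
\]
For $I\in\mathcal I_j$ with $j<L$, \eqref{cantor} gives $\int_{I_-\cap E_{j+L}}f\approx L2^{-j}$ and $\int_{I_+}g\approx K|I|^{1/4+\eta}$. Since $a-1=-\frac14-\eta$, each such interval contributes $\gtrsim KL2^{-j}$ to $\ip{[M_b,S_L]f}g$. There are $2^j$ intervals in each of the $L$ generations, so this pairing is $\gtrsim KL^2$. Hence
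\[
\|[M_b,T_L]\|_{L^p(u)\to L^p(v)}\gtrsim KL^\alpha\gtrsim K^{\gamma_p-\frac1p+\alpha p^\sharp}\|b\|_{\BMO_{v,u}} .
\]
Taking $\lambda=K^{-1/p}$ in \eqref{blockweight} produces a $2\times2$ weight $W$ with $\Ap{W}\lesssim K$ and
\[
\|T_L\otimes\I_2\|_{L^p(W)\to L^p(W)}\gtrsim K^{1/p'}L^\alpha=K^{\gamma_p+\alpha p^\sharp}.
\]

For the conjugate exponent $p'\ge2$, pass to the adjoint and the dual weights. Their A${}_{p'}$ characteristics are $\lesssim L$, and the bound for the norm of $b$ is unchanged. Moreover $L^{\gamma_{p'}}=K^{\gamma_p}$ and $L^{1/p'}=K^{1/p}$. So both lower bounds hold for $p'$, with $L$ in the role of $K$.

To obtain a single operator, add translates of the $T_L$ placed on disjoint unit intervals. The sum is block diagonal, so it still has scalar modulus $Ct^\alpha$. For $d>1$, replace each interval $I$ by the cubes $I\times J$, where $J\subset[0,1]^{d-1}$ is dyadic of side $|I|$. Let the weights and the symbol depend only on the first variable, and restrict the test functions to $[0,1]^d$. All the estimates above remain valid. \qed

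\end{document}
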